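\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\artanh}{artanh}
\newcommand{\dwp}{\operatorname{dist}_{wp}}
\newcommand{\Tb}{\overline{\Teich}}
\newcommand{\bd}{\partial_\infty}
\newcommand{\lsys}{\ell_{sys}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\EL}{\mathcal{EL}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
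\theoremstyle{definition}
\newtheorem{question}{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Ending laminations]{The ending lamination problem for Weil-Petersson geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The short curves along a Weil-Petersson geodesic ray give rise to the ending lamination of Brock, Masur and Minsky. We prove that minimal filling ending laminations determine rays in the Teichm\"uller space of genus $g$ with $n$ punctures if and only if $3g-3+n\leq 3$. In every other case, a single uniquely ergodic lamination is the ending lamination of a family of dimension $\lfloor\frac{3g-3+n}{2}\rfloor-1$ of rays from one point, any two of which diverge linearly. This dimension is optimal up to $1$.

We also find what the lamination does determine. The rays with a given minimal filling ending lamination form exactly one component of the Tits boundary, and any two distinct such laminations are the ends of a bi-infinite geodesic. The component is a single point unless the systole tends to $0$ at a definite rate along its rays.
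\end{abstract}

\maketitle

\section{Introduction}

Fix an oriented surface $S=S_{g,n}$ of genus $g$ with $n$ punctures, whose \emph{complexity} $\zeta(S)=3g-3+n$ is at least $2$. We write $\Teich(S)$ for its Teichm\"uller space with the Weil-Petersson metric, and $\dwp$ for the distance. This metric is negatively curved \cite{Tro86,Wol86} and geodesically convex \cite{Wol87}. It is not complete, and its completion $\Tb(S)$ is a CAT(0) space which is not locally compact \cite{DW03,Wol03,Yam04}.

Wolpert \cite[p.~274]{Wol06} asked how the systole behaves along Weil-Petersson geodesics. One side of this problem concerns the length $\lsys$ of the systolic curves. Wu \cite{Wu19} proved that $\sqrt{\lsys}$ is uniformly Lipschitz, and deduced that the inradius of moduli space grows like $\sqrt{\ln g}$. The companion problem on the diameter \cite{CP12} has since been solved as well \cite{Wu26}.

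The present paper concerns the other side, namely the curves themselves. Brock, Masur and Minsky \cite{BMM10,BMM11} used the limits of the short curves along a geodesic ray $r$ to define its \emph{ending lamination}. Let $\EL(S)$ be the set of minimal filling laminations. The ending lamination of $r$ is $\lambda\in\EL(S)$ exactly when, as $t\to\infty$, the systolic curves of $r(t)$ accumulate in Thurston's sphere $\PML(S)$ only on measures supported on $\lambda$ (see Lemma \ref{ending}).

The basic problem of the theory is whether this invariant classifies geodesics. For a disconnected lamination it cannot, since a ray in a product stratum may move at different speeds in the factors. So the real question is the following.

\begin{question}\label{q}
Is every $\lambda\in \EL(S)$ the ending lamination of exactly one ray from a given point? Are two distinct laminations in $\EL(S)$ the ending laminations of exactly one bi-infinite geodesic?
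\end{question}

The analogous questions have positive answers for Teichm\"uller geodesics with uniquely ergodic laminations \cite{HM79,GM91}, and for doubly degenerate hyperbolic $3$-manifolds \cite{Min10,BCM12}. For the Weil-Petersson metric, it was proved in \cite{BMM10} that a ray which is \emph{recurrent} to the thick part is determined by its ending lamination and its starting point. Further classes of geodesics were studied in \cite{Mod15,Mod16,BMo15,BLMR19,MiM21}. We are not aware of an answer to Question \ref{q} in general, even for uniquely ergodic laminations. We answer it here for every $S$.

\medskip
\noindent\textbf{Notation.} Rays are infinite and have unit speed. The set of asymptote classes of rays in $\Tb(S)$ is denoted by $\bd$. It is in bijection with the set of rays from any given $X\in\Teich(S)$. For $\lambda\in\EL(S)$, let $\partial_\lambda\subset\bd$ consist of the classes with ending lamination $\lambda$. Finally,
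\[\Delta^{d}=\{u\in\mathbb{R}^{d+1};\ |u|=1,\ u_j\geq0 \text{ for all } j\}\]
is the right-angled spherical simplex.
\medskip

The main result says that uniqueness fails.

\begin{theorem}\label{mt-simplex}
Assume that $\zeta(S)\geq4$, and put $d=\lfloor \zeta(S)/2\rfloor-1\geq1$. There is a uniquely ergodic $\lambda\in\EL(S)$ with the following property. From every $X\in\Teich(S)$ there is a continuous family of rays $\{r_u\}_{u\in\Delta^d}$, all with ending lamination $\lambda$, such that
\[\lim_{t\to\infty}\frac{\dwp(r_u(t),r_v(t))}{t}=|u-v|\qquad\text{for all } u,v\in\Delta^d.\]
\end{theorem}

The systolic curves along all these rays converge to one and the same point of $\PML(S)$. So uniqueness cannot be restored by recording weights or transverse measures on the ending lamination.

The next result gives the existence half of Question \ref{q}, and the statement which replaces uniqueness. Recall that the \emph{Tits distance} between two points of $\bd$ is the infimum of the lengths of the paths joining them, measured in the angle metric $\angle$ (see Section \ref{np}).

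\begin{theorem}\label{mt-tits}
Let $\lambda\in\EL(S)$.
\begin{enumerate}
\item The set $\partial_\lambda$ is nonempty.
\item Let $\xi\in\partial_\lambda$ and $\eta\in\bd$. Their Tits distance is at most $2\pi$ if $\eta\in\partial_\lambda$, and is infinite otherwise.
\item If $\xi\in\partial_\lambda$ and $\eta\in\bd\setminus\partial_\lambda$, then exactly one bi-infinite geodesic joins $\eta$ to $\xi$. It is contained in $\Teich(S)$.
\end{enumerate}
\end{theorem}

Part (3) was proved in \cite{BMM10} when $\xi$ is the class of a recurrent ray.

Theorem \ref{mt-simplex} is sharp in two ways. Let $D(S)$ be the largest $d$ such that $(\partial_\lambda,\angle)$ contains a topological $d$-ball for some $\lambda\in\EL(S)$.

\begin{theorem}\label{mt-dim}
If $\zeta(S)\leq3$, then $\partial_\lambda$ is a single point for every $\lambda\in\EL(S)$. In general,
\[\Big\lfloor\frac{3g-3+n}{2}\Big\rfloor-1\leq D(S)\leq\Big\lceil\frac{3g-3+n}{2}\Big\rceil-1.\]
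\end{theorem}

Thus $D(S)$ is known exactly when $\zeta(S)$ is even or equal to $3$. For the other odd complexities we do not decide between the two values. For closed surfaces, $D(S)$ is asymptotic to $3g/2$.

By Theorem \ref{mt-tits}, the bi-infinite geodesics with ending laminations $\lambda^-\neq\lambda^+$ in $\EL(S)$ are parametrized by $\partial_{\lambda^-}\times\partial_{\lambda^+}$. So the three theorems combine as follows.

\begin{corollary}
Any two distinct laminations in $\EL(S)$ are the ending laminations of a bi-infinite Weil-Petersson geodesic. This geodesic is unique for all pairs if and only if $3g-3+n\leq3$. If $3g-3+n\geq4$, uniqueness fails for some pair of uniquely ergodic laminations.
\end{corollary}

Our last result returns to the length of the systolic curves. Let $\kappa(\epsilon)$ be the largest number in $(0,1]$ such that all sectional curvatures on $\{\lsys\geq\epsilon\}$ are at most $-\kappa(\epsilon)$. It exists by Mumford's compactness theorem.

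\begin{theorem}\label{mt-sys}
Let $r$ be a ray in $\Teich(S)$ with ending lamination $\lambda\in\EL(S)$, and put $s(t)=\lsys(r(t))$. If
\[\int_0^\infty \sqrt{s(t)}\;\kappa\big(s(t)/4\big)\,dt=\infty,\]
then $\partial_\lambda$ is a single point.
\end{theorem}

The hypothesis holds for recurrent rays, and also for rays which leave the thick part slowly enough. Consequently the systole tends to $0$ along every ray in Theorem \ref{mt-simplex}.

Here is the picture behind Theorem \ref{mt-simplex}. Pseudo-Anosov maps on two disjoint subsurfaces span a flat quadrant in a boundary stratum. If $\zeta(S)\geq 4$, there is enough room to replace one subsurface by another while keeping the second one. When this is done far from the base point, the quadrant barely changes as seen from that point. Repeating the operation produces a staircase with rapidly growing steps, which contains rays of all slopes. All these rays see the same short curves. Unique ergodicity is then arranged by Dehn twists, whose powers are bounded in the Weil-Petersson metric but contract $\PML(S)$ strongly. We carry this out as a Baire category argument, so that no estimates on the steps are needed.

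Infinite compositions of maps supported on subsurfaces are a familiar source of exotic laminations and geodesics \cite{Gab09,LLR18,BLMR19}. Staircases of flats are known in CAT(0) cube complexes; compare \cite{CK00,FLM18}. The proof of visibility follows the scheme of Behrstock's divergence estimates \cite{Beh06}. The proof of Theorem \ref{mt-sys} is a quantitative form of the curvature argument in \cite{BMM10}, and uses Wu's Lipschitz bound.

\medskip
\noindent\textbf{Plan of the paper.} Section \ref{np} collects the results that we quote. Section \ref{rays} describes $\partial_\lambda$ through sublevel sets of length functions. Theorem \ref{mt-tits} is proved in Section \ref{vis}, and Theorem \ref{mt-simplex} in Section \ref{simplex}. Section \ref{last} contains the proofs of Theorems \ref{mt-dim} and \ref{mt-sys}.

\section{Notations and Preliminaries}\label{np}

\subsection{Measured laminations}
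A \emph{curve} is an isotopy class of essential, nonperipheral simple closed curves. We denote by $\ML(S)$ the space of compactly supported measured laminations, by $i(\cdot,\cdot)$ the intersection number, and by $|\mu|$ the support of $\mu$. We fix a metric on the sphere $\PML(S)$.

A measured lamination $\mu$ is \emph{arational} if $i(\mu,\alpha)>0$ for every curve $\alpha$. This is equivalent to $|\mu|\in\EL(S)$. If $\mu$ is arational and $i(\mu,\nu)=0$ with $\nu\ne0$, then $|\nu|=|\mu|$. Put
\[N(\mu)=\{[\nu]\in\PML(S);\ i(\mu,\nu)=0\}.\]
This set is compact, and it is a single point exactly when $\mu$ is arational and uniquely ergodic. By the continuity of $i$, the function $[\mu]\mapsto\diam N(\mu)$ is upper semicontinuous.

We need two facts about the action of mapping classes; see \cite[Chapter 3 and the Appendix]{Iva92}.
\begin{enumerate}
\item[(L1)] Let $T_\gamma$ be the Dehn twist about a curve $\gamma$. As $M\to\infty$, $T_\gamma^M$ converges to the constant $[\gamma]$ uniformly on compact subsets of $\{[\nu];\ i(\nu,\gamma)>0\}$.
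\item[(L2)] Let $\psi$ be supported on a connected subsurface and be pseudo-Anosov on it, with attracting and repelling measured laminations $\mu^+_\psi$ and $\mu^-_\psi$. If $i(\nu,\mu_\psi^-)>0$, then $\psi^M[\nu]\to[\mu_\psi^+]$.
\end{enumerate}

\subsection{The Weil-Petersson metric and its completion}
The completion $\Tb(S)$ is the union of the strata $\sT_Q$, where $Q$ is a possibly empty multicurve and $\sT_Q$ consists of the surfaces on which exactly the curves of $Q$ are pinched \cite{Mas76}. The following facts are proved in \cite{DW03,Wol03,Yam04}.
\begin{enumerate}
\item[(W1)] The interior of a geodesic segment lies in the stratum of the curves pinched at both endpoints. In particular, a ray starting in $\Teich(S)$ stays in $\Teich(S)$, and a bi-infinite geodesic lies in one stratum.
\item[(W2)] The closure $\overline{\sT}_Q$ is convex. It is isometric to the product of the spaces $\Tb(Y)$ over the components $Y$ of $S\setminus Q$.
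\item[(W3)] A pseudo-Anosov mapping class translates along an axis in $\Teich(S)$. This also holds in complexity one.
\end{enumerate}

The length $\ell_\mu(X)$ is continuous on $\ML(S)\times\Teich(S)$. For $\mu\ne0$ it is strictly convex along geodesics in $\Teich(S)$ \cite{Wol87,Wol08,Wolf12}. The collar lemma gives
\begin{equation}\label{collar}
\ell_\mu(X)\geq w(\ell_\alpha(X))\, i(\mu,\alpha),
\end{equation}
where $w$ is positive and decreasing, and $w(\ell)\to\infty$ as $\ell\to0$.

Let $B$ be the Bers constant of $S$. A curve is \emph{short} on $X$ if its length is at most $B$. Systolic curves are short. For each $X$ we fix a pants decomposition $P(X)$ made of short curves. The distance from $X$ to the point where $P(X)$ is pinched is at most $\sqrt{2\pi\zeta(S)B}$ \cite{Wol08}. Hence infinitely many different curves are short along any ray.

\begin{theorem}[Wu {\cite[Theorem 1.3]{Wu19}}]\label{lip}
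The function $\sqrt{\lsys}$ is $K$-Lipschitz on $\Teich(S)$ for a universal constant $K$.
\end{theorem}

\subsection{The boundary at infinity}
We refer to \cite[II.8, II.9]{BH99} and \cite[II.4]{Bal95}. Fix a base point $X\in\Teich(S)$, and let $r_\xi$ be the ray from $X$ to $\xi\in\bd$. Following \cite{Mor16}, put
\[\varrho(\xi,\eta)=\inf\{1/T;\ \dwp(r_\xi(T),r_\eta(T))\leq1\}.\]
By the convexity of the distance function, $\varrho$ is a complete metric, and convergence in $\varrho$ is locally uniform convergence of rays. Asymptotic rays whose origins are at distance $a$ stay within distance $a$. So moving the base point by a distance $a$ in $\Tb(S)$ changes $\varrho$ by a factor of at most $1+2a$. Thus
\begin{equation}\label{equi}
\varrho(f\xi,f\eta)\leq\big(1+2\dwp(X,fX)\big)\,\varrho(\xi,\eta)
\end{equation}
for every isometry $f$. Unless we say otherwise, $\bd$ carries the metric $\varrho$.

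The \emph{angle} $\angle(\xi,\eta)\in[0,\pi]$ is the supremum of the angles $\angle_Y(\xi,\eta)$ over all $Y\in\Tb(S)$. It is another metric on $\bd$. For $a,b\geq0$,
\begin{equation}\label{cone}
\lim_{t\to\infty}\frac{\dwp(r_\xi(at),r_\eta(bt))}{t}=\sqrt{a^2+b^2-2ab\cos\angle(\xi,\eta)},
\end{equation}
and the quotient is nondecreasing in $t$. The angle $\angle_{r_\xi(t)}(\xi,\eta)$ is also nondecreasing in $t$. In a \emph{proper} CAT(0) space, two boundary points which are not joined by a bi-infinite geodesic have Tits distance at most $\pi$ \cite[Proposition II.9.21]{BH99}.

\subsection{The curve graph}
The curve graph $\sC(S)$ is Gromov hyperbolic \cite{MM99}, and its boundary is $\EL(S)$. A sequence of curves converges to $\lambda\in\EL(S)$ if and only if all its accumulation points in $\PML(S)$ are supported on $\lambda$ \cite{Kla99}. Every boundary point is the limit of a geodesic ray in $\sC(S)$ \cite{Min10}.

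Let $W\subseteq S$ be a connected essential subsurface with $\zeta(W)\geq1$. We denote by $d_W(Y,Y')$ the diameter in $\sC(W)$ of the union of the subsurface projections of $P(Y)$ and $P(Y')$. Write $[a]_A=a$ if $a\geq A$, and $[a]_A=0$ otherwise.

\begin{theorem}[Masur--Minsky \cite{MM00}, Brock \cite{Bro03}]\label{mm}
\leavevmode
\begin{enumerate}
\item If $W\neq S$ and every vertex of a geodesic in $\sC(S)$ meets $W$ essentially, then the projection of this geodesic to $\sC(W)$ has diameter bounded in terms of $S$.
\item For every sufficiently large $A$, the quantities $\dwp(Y,Y')$ and $\sum_W[d_W(Y,Y')]_A$ agree up to multiplicative and additive constants depending on $A$ and $S$.
\end{enumerate}
\end{theorem}

\section{Rays with a given ending lamination}\label{rays}

In this section we express the ending lamination through length functions, and prove the first part of Theorem \ref{mt-tits}. The first two lemmas are essentially contained in \cite{BMM10}. We include their short proofs.

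\begin{lemma}\label{bounded}
Suppose that some ray in the class $\xi$ lies in the closure of $\{\ell_\mu\leq C\}$ in $\Tb(S)$. Then $\ell_\mu$ is nonincreasing along the ray from any $Y\in\Teich(S)$ to $\xi$.
\end{lemma}

\begin{proof}
Choose points $Y_k\in\{\ell_\mu\leq C\}$ which go to infinity within distance $1$ of the given ray. The segments $[Y,Y_k]$ converge to the ray from $Y$ to $\xi$. By convexity, $\ell_\mu\leq\max\{C,\ell_\mu(Y)\}$ on these segments, and hence on the ray. A bounded convex function on $[0,\infty)$ is nonincreasing.
\end{proof}

In this situation we say that $\mu$ is \emph{bounded along $\xi$}. For example, a curve $\gamma$ is bounded along the class of every ray in $\overline{\sT}_\gamma$.

\begin{lemma}\label{ending}
Let $r$ be a ray in $\Teich(S)$ and let $\lambda\in\EL(S)$. The following are equivalent.
\begin{enumerate}
\item Some measured lamination with support $\lambda$ has bounded length along $r$.
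\item Whenever $t_k\to\infty$ and $\alpha_k$ is short on $r(t_k)$, every accumulation point of $[\alpha_k]$ is supported on $\lambda$.
\item For one such sequence, some accumulation point is supported on $\lambda$.
\end{enumerate}
If these conditions hold, the length of every curve tends to infinity along $r$.
\end{lemma}

\begin{proof}
Clearly (2) implies (3). Assume (3), and normalize so that $\alpha_k/\ell_{\alpha_k}(r(0))\to\nu$ along a subsequence, with $|\nu|=\lambda$. Since $\nu$ is not a curve, $\ell_{\alpha_k}(r(0))\to\infty$. For $t\leq t_k$, convexity gives $\ell_{\alpha_k}(r(t))\leq\max\{\ell_{\alpha_k}(r(0)),B\}$. Dividing and passing to the limit, we get $\ell_\nu(r(t))\leq1$. This is (1).

Assume that (1) holds for $\mu$. Take any sequence of distinct curves $\alpha_k$, short at times $t_k\to\infty$, such that $[\alpha_k]\to[\nu]$. Such sequences exist. If $\mu'$ has bounded length along $r$, then $i(\mu',\alpha_k)$ is bounded by \eqref{collar}, and so $i(\mu',\nu)=0$. With $\mu'=\mu$ this shows that $|\nu|=\lambda$. It follows that $\mu'$ cannot be a curve. By convexity, the length of every curve tends to infinity. Hence each curve occurs only finitely often in a sequence as in (2), and the argument just given proves (2).
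\end{proof}

In \cite{BMM10}, the ending lamination of $r$ is the union of the curves whose lengths tend to $0$ and the supports of the limits of distinct curves from short pants decompositions along $r$. So the conditions of Lemma \ref{ending} hold exactly when the ending lamination is $\lambda$. In other words,
\begin{equation}\label{fiber}
\partial_\lambda=\bigcup_{|\mu|=\lambda}E(\mu),\qquad\text{where } E(\mu)=\{\xi\in\bd;\ \mu\text{ is bounded along }\xi\}.
\end{equation}

The next proposition recovers local compactness.

\begin{proposition}\label{proper}
Let $\mu$ be arational. Then $E(\mu)$ is nonempty, and any two of its points have Tits distance at most $\pi$.
\end{proposition}

\begin{proof}
Consider the convex set $H=\{Y\in\Teich(S);\ \ell_\mu(Y)\leq\ell_\mu(X)\}$. Along a sequence which converges to a boundary stratum, the length of some curve $\gamma$ tends to $0$. Since $i(\mu,\gamma)>0$, inequality \eqref{collar} shows that $\ell_\mu\to\infty$ along it. Hence $H$ is closed in $\Tb(S)$. It is therefore a complete, locally compact CAT(0) space, and it is proper by the Hopf--Rinow theorem. By Lemma \ref{bounded}, its boundary at infinity is $E(\mu)$.

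The earthquake path from $X$ along $\mu$ preserves $\ell_\mu$ and leaves every compact set. So $H$ is not compact, and it contains a ray. On the other hand, $H$ contains no bi-infinite geodesic, because $\ell_\mu$ would be bounded and strictly convex on it. The bound on the Tits distance follows.
\end{proof}

\section{Visibility}\label{vis}

This section proves Theorem \ref{mt-tits}. The idea is that a path which stays at distance $R$ from $X$ must spend a length comparable to $R$ on each definite step towards $\lambda$ in the curve graph.

Fix $\lambda\in\EL(S)$ and a geodesic ray $\beta_0,\beta_1,\dots$ in $\sC(S)$ converging to $\lambda$. Choose $X_m\in\Teich(S)$ on which $\beta_m$ is so short that $\beta_m\in P(X_m)$. For $Y\in\Teich(S)$, choose a curve $\alpha(Y)\in P(Y)$, and let $h(Y)$ be the index of a vertex $\beta_m$ nearest to $\alpha(Y)$.

By hyperbolicity and Theorem \ref{mm}, there is an integer $b$ such that $|h(Y)-h(Y')|\leq b$ whenever $\dwp(Y,Y')\leq1$. Moreover, $h(Y_k)\to\infty$ if and only if $\alpha(Y_k)\to\lambda$. So Lemma \ref{ending} gives
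\begin{equation}\label{height}
\xi\in\partial_\lambda\quad\Longleftrightarrow\quad\lim_{t\to\infty}h(r_\xi(t))=\infty.
\end{equation}

\begin{lemma}\label{cross}
There are an integer $e$, a constant $C$ and constants $C_m$, $m\geq e$, with the following property. If $h(Y)\leq m-e$ and $h(Y')\geq m+e$, then
\[\dwp(X,Y)\leq C\dwp(Y,Y')+C_m.\]
\end{lemma}

\begin{proof}
Consider geodesics $[\alpha(Y),\beta_{m-e}]$ and $[\beta_m,\alpha(Y')]$ in $\sC(S)$. Up to an error depending only on $S$, their nearest point projections to the ray $(\beta_k)$ have indices at most $m-e$ and at least $m$ respectively. So, if $e$ is large, these two geodesics are at distance at least $3$ from each other.

Let $W\neq S$. Two curves which both miss $W$ are at distance at most $2$. Hence all the vertices of one of the two geodesics meet $W$. By Theorem \ref{mm}(1), either $d_W(Y,X_{m-e})$ or $d_W(X_m,Y')$ is bounded by a constant $M$ depending only on $S$. In both cases,
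\begin{equation}\label{dW}
d_W(Y,X_m)\leq d_W(Y,Y')+d_W(X_{m-e},X_m)+M.
\end{equation}
After enlarging $M$, this also holds for $W=S$, because a geodesic from $\alpha(Y)$ to $\alpha(Y')$ passes uniformly close to $\beta_m$.

For $A\geq M$, inequality \eqref{dW} implies
\[[d_W(Y,X_m)]_{3A}\leq3[d_W(Y,Y')]_A+3[d_W(X_{m-e},X_m)]_A.\]
Summing over $W$ and applying Theorem \ref{mm}(2), we obtain
\[\dwp(Y,X_m)\leq C\big(\dwp(Y,Y')+\dwp(X_{m-e},X_m)+1\big).\]
The lemma follows from the triangle inequality.
\end{proof}

\begin{proposition}\label{diverge}
Let $\xi\in\partial_\lambda$ and $\eta\in\bd\setminus\partial_\lambda$. For every $L>0$ there is $R>0$ such that every path in $\Teich(S)$ from $r_\eta(R)$ to $r_\xi(R)$ which stays at distance at least $R$ from $X$ has length greater than $LR$.
\end{proposition}

\begin{proof}
By \eqref{height}, there is an integer $m_0\geq 0$ such that $h(r_\eta(R))\leq m_0$ for arbitrarily large $R$. Fix an integer $k>2LC$, and put $m_j=m_0+j(2e+b)$ for $1\leq j\leq k$. Choose $R>2\max_{1\leq j\leq k} C_{m_j}$ such that $h(r_\eta(R))\leq m_0$ and $h(r_\xi(R))\geq m_k+e$.

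Mark points along the path, including its endpoints, so that consecutive ones are at distance at most $1$. Let $Y_0=r_\eta(R)$, and let $Y_j$ be the first marked point with $h(Y_j)\geq m_j+e$. These points occur in order, and $h(Y_{j-1})\leq m_j-e$. Lemma \ref{cross} gives $\dwp(Y_{j-1},Y_j)\geq R/(2C)$. So the length of the path is at least $kR/(2C)>LR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-tits}]
Part (1) follows from \eqref{fiber} and Proposition \ref{proper}.

For Part (2), suppose first that $\xi\in E(\mu)$ and $\eta\in E(\nu)$ with $|\mu|=|\nu|=\lambda$. The set $E(\mu+\nu)$ is nonempty, and is contained in $E(\mu)\cap E(\nu)$. By Proposition \ref{proper}, the Tits distance from $\xi$ to $\eta$ is at most $2\pi$.

Now let $\eta\notin\partial_\lambda$. By \eqref{cone}, the map $\omega\mapsto r_\omega(R)$ is $R$-Lipschitz on $(\bd,\angle)$. So a path of finite length $L$ from $\eta$ to $\xi$ would give, for every $R$, a path of length at most $LR$ on the sphere of radius $R$ about $X$. This contradicts Proposition \ref{diverge}.

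For Part (3), let $R$ be given by Proposition \ref{diverge} with $L=\pi$. For $t>R$, let $\sigma_t$ be the segment from $r_\eta(t)$ to $r_\xi(t)$.

\begin{claim}\label{c-ball}
The segment $\sigma_t$ meets the closed ball of radius $R$ about $X$.
\end{claim}

Suppose it does not, and put $f(s)=\dwp(X,\sigma_t(s))$. Since the curvature is negative, $ff''\geq1-(f')^2$. By Rauch's comparison theorem, the radial projection of $\sigma_t$ to the sphere of radius $R$ has speed at most $R\sqrt{1-(f')^2}/f$. This vanishes where $|f'|=1$, and is at most $R(\arcsin f')'$ elsewhere. So the projection has length at most $\pi R$. This contradicts the choice of $R$, and proves Claim \ref{c-ball}.

On $\Tb(S)$, the functions
\[\Phi_t(Y)=\dwp(Y,r_\xi(t))+\dwp(Y,r_\eta(t))-2t\]
decrease to the sum $\Phi=b_\xi+b_\eta$ of the two Busemann functions. Each $\Phi_t$ attains its minimum on $\sigma_t$, and so at a point $Y_t$ of the ball in Claim \ref{c-ball}. For every $Y$ we have $\Phi(Y_t)\leq\Phi_t(Y_t)\leq\Phi_t(Y)$. Hence $\Phi(Y_t)\to\inf\Phi$, and this infimum is finite.

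Let $Z_k$ be the point nearest to $X$ in the closed convex set $\{\Phi\leq\inf\Phi+1/k\}$. Then $\dwp(X,Z_k)\leq R$. For $l\geq k$, the CAT(0) inequality gives
\[\dwp(Z_k,Z_l)^2\leq\dwp(X,Z_l)^2-\dwp(X,Z_k)^2.\]
So $Z_k$ converges to a point $Z$ which minimizes $\Phi$.

Let $Z^+$ and $Z^-$ be the points at distance $s$ from $Z$ on the rays from $Z$ to $\xi$ and to $\eta$. From $\Phi(Z^+)\geq\Phi(Z)$ we get
\[b_\eta(Z^+)\geq b_\eta(Z)+s=b_\eta(Z^-)+2s.\]
Thus $\dwp(Z^-,Z^+)=2s$, and the two rays form a bi-infinite geodesic.

By (W1), any bi-infinite geodesic from $\eta$ to $\xi$ lies in one stratum. No curve is bounded along $\xi$, by Lemma \ref{ending}, so this stratum is $\Teich(S)$. Two different such geodesics would bound a flat strip in $\Teich(S)$ \cite[Theorem II.2.13]{BH99}, which negative curvature forbids.
\end{proof}

\section{Simplices of rays}\label{simplex}

This section proves Theorem \ref{mt-simplex}. We assume that $\zeta(S)\geq4$, and put $p=\lfloor\zeta(S)/2\rfloor\geq2$ and $\Delta=\Delta^{p-1}$.

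The proof has three steps. Flats in boundary strata give simplices in $\bd$, and we first show that one factor of such a flat can be changed with almost no effect on the simplex. Next we use this to find limits of these simplices whose laminations fill $S$. Finally we use Dehn twists to obtain unique ergodicity.

\subsection{Systems of pseudo-Anosov maps}
A \emph{system} is a tuple $\Psi=(\psi_1,\dots,\psi_p)$ of mapping classes of the following kind. There are a multicurve $Q$ and distinct components $Y_1,\dots,Y_p$ of $S\setminus Q$, with $\zeta(Y_j)\geq1$, such that $\psi_j$ is supported on $Y_j$ and is pseudo-Anosov on it. The system is \emph{complete} if $Q$ consists of $p-1$ separating curves. In that case the $Y_j$ are all the components of $S\setminus Q$, and we call them the \emph{pieces}.

Complete systems exist. Indeed, cut $g$ one-holed tori off $S$, and cut the remaining planar surface into a chain of $g+n-2\geq1$ pairs of pants. Join consecutive pairs of pants in twos, and add a leftover one, if any, to a neighboring part. This cuts $S$ along separating curves into $\lceil\zeta(S)/2\rceil$ parts of positive complexity. If $\zeta(S)$ is odd, join two adjacent parts.

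For a complete system we have $\sum_j\zeta(Y_j)=\zeta(S)-(p-1)\geq p+1$. Hence
\begin{equation}\label{large}
\text{every complete system has a piece of complexity at least } 2.
\end{equation}
We call such a piece \emph{large}.

Let $\Psi$ be any system, and let $c_j$ be the axis of $\psi_j$ in $\Teich(Y_j)$, oriented in the direction of translation. For $u\in\Delta$, let $F_\Psi(u)\in\bd$ be the class of the ray
\[t\mapsto\big(c_1(u_1t),\dots,c_p(u_pt)\big)\]
in $\overline{\sT}_Q$, where the coordinates in any remaining factors are constant. By (W2), these rays fill a Euclidean orthant. So there is a constant $a_\Psi$ such that, for all $u,v\in\Delta$ and $t>0$,
\begin{equation}\label{flat}
t|u-v|-a_\Psi\leq\dwp\big(r_{F_\Psi(u)}(t),r_{F_\Psi(v)}(t)\big)\leq t|u-v|.
\end{equation}
Here the upper bound follows from the monotonicity in \eqref{cone}.

Thus $F_\Psi$ belongs to the space $C(\Delta,\bd)$ of continuous maps, which is complete for the uniform metric induced by $\varrho$. We associate with $\Psi$ the point
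\[x(\Psi)=\big(F_\Psi,[\mu^+_{\psi_1}],\dots,[\mu^+_{\psi_p}]\big)\in C(\Delta,\bd)\times\PML(S)^p.\]

\begin{lemma}\label{replace}
Let $\Psi$ be a system. Suppose that replacing $\psi_j$ by a map $\phi$, which is pseudo-Anosov on a subsurface $W$, gives another system. Suppose also that one of $W$ and $Y_j$ is properly contained in the other. Let $\Psi_M$ be obtained from $\Psi$ by replacing $\psi_j$ with $\psi_j^M\phi\psi_j^{-M}$. Then $x(\Psi_M)\to x(\Psi)$ as $M\to\infty$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_j$, and let $Z$ be the larger of $W$ and $Y_j$. Then $\zeta(Z)\geq2$. Exactly one of $\mu_\phi^+$ and $\mu_\psi^-$ is arational in $Z$, so $i(\mu_\phi^+,\mu_\psi^-)>0$. By (L2), $\psi^M[\mu_\phi^+]\to[\mu_\psi^+]$. It remains to prove that $F_{\Psi_M}\to F_\Psi$.

Both $\psi$ and $\phi$ translate along axes in $\Tb(Z)$. Denote their ends by $\psi^\pm$ and $\phi^\pm$. One of the two maps is pseudo-Anosov on $Z$. The length of its attracting lamination is bounded along the forward half of its axis, and likewise for the repelling one along the backward half. So both ends of this axis have ending laminations in $\EL(Z)$. The other axis lies in a boundary stratum of $\Tb(Z)$, so some curve is bounded along its ends. By Lemma \ref{ending} and Theorem \ref{mt-tits}(3), applied to $Z$, there is a bi-infinite geodesic $c'$ from $\psi^-$ to $\phi^+$.

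Let $c$ be the axis of $\psi$, and let $\tau$ be its translation length. Put $a=\dwp(c(0),c'(0))$. Then $\dwp(c(-s),c'(-s))\leq a$ for $s\geq0$. Hence, at time $s$, the ray from $c(-s)$ to $\phi^+$ is within distance $a$ of $c'(0)$, and so within distance $2a$ of $c(0)$. Take $s=M\tau$ and apply $\psi^M$. We find that, at time $M\tau$, the ray from $c(0)$ to $\psi^M\phi^+$ is within distance $2a$ of $c(M\tau)$. Therefore $\psi^M\phi^+\to\psi^+$ in the boundary of $\Tb(Z)$.

The orthants of $\Psi$ and of all the $\Psi_M$ lie in one closed stratum which has $\Tb(Z)$ as a factor. Base their rays at a common point of this stratum. The rays to $F_{\Psi_M}(u)$ and to $F_\Psi(u)$ then differ only in the factor $\Tb(Z)$. There they are the rays to $\psi^M\phi^+$ and to $\psi^+$, traversed with speed $u_j\leq1$. So they converge to each other on bounded intervals, uniformly in $u$. Moving the base point to $X$ changes $\varrho$ by a bounded factor, and the lemma follows.
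\end{proof}

\subsection{Filling limits}
Let $\sX$ be the closure of $\{x(\Psi);\ \Psi\text{ is complete}\}$. It is a complete metric space. Every point $(F,[\mu_1],\dots,[\mu_p])$ of $\sX$ satisfies $i(\mu_j,\mu_k)=0$ for all $j,k$.

\begin{proposition}\label{filling}
The points of $\sX$ for which $\mu_1$ is arational are dense in $\sX$.
\end{proposition}

\begin{proof}
For a curve $\alpha$, let $U_\alpha\subset\sX$ be the open set where $i(\alpha,\mu_j)>0$ for some $j$.

\begin{claim}\label{c-dense}
The set $U_\alpha$ is dense.
\end{claim}

Let $\Psi$ be complete, with multicurve $Q$. If $\alpha\notin Q$, then $\alpha$ meets some piece essentially, and $x(\Psi)\in U_\alpha$. So assume that $\alpha\in Q$.

The pieces are the vertices of a tree whose edges are the curves of $Q$. By \eqref{large}, there is a shortest edge path which starts at a large piece $Y_j$ and whose last edge is $\alpha$. We prove that $x(\Psi)\in\overline{U}_\alpha$ by induction on the length of this path. Let $\gamma$ be its first edge, and let $Y_k$ be the piece on the other side of $\gamma$.

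There is a curve $\delta$ in $Y_j$ which separates $\gamma$ from a subsurface $W\subset Y_j$ of complexity one. If $Y_j$ has positive genus, take for $W$ a one-holed torus. Otherwise $Y_j$ is a sphere with at least five holes, and we let $\delta$ enclose three holes other than $\gamma$.

Apply Lemma \ref{replace} to the index $j$ and a pseudo-Anosov map on $W$. We obtain a system $\Psi'$, with $x(\Psi')$ as close to $x(\Psi)$ as we like, in which $Y_j$ is replaced by $W'=\psi_j^MW$. The curve $\delta'=\psi_j^M\delta$ separates $W'$ from $\gamma$ in $Y_j$, and it is separating in $S$.

Let $Z$ be the union of $Y_k$ and $Y_j\setminus W'$, joined along $\gamma$. Apply Lemma \ref{replace} again, now to $\Psi'$, the index $k$ and a pseudo-Anosov map on $Z$. Since $\psi_k$ preserves $Z$, we obtain a complete system $\Psi''$ with multicurve $(Q\setminus\{\gamma\})\cup\{\delta'\}$. The point $x(\Psi'')$ is as close to $x(\Psi')$ as we like.

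If $\gamma=\alpha$, then $\alpha$ is essential in $Z$, and $x(\Psi'')\in U_\alpha$. Otherwise the rest of the edge path persists in the new tree and starts at the large piece $Z$. By induction, $x(\Psi'')\in\overline{U}_\alpha$. This proves Claim \ref{c-dense}.

By Baire's theorem, $\bigcap_\alpha U_\alpha$ is dense. At a point of this set, $\mu_1+\dots+\mu_p$ is a measured lamination which meets every curve. So it is arational, and hence so is $\mu_1$.
\end{proof}

\subsection{Unique ergodicity}
Let $\sY\subset C(\Delta,\bd)\times\PML(S)$ be the closure of the set of pairs $(F_\Psi,[\gamma])$, where $\Psi$ is a complete system and $\gamma$ is a curve of its multicurve. This is a nonempty complete metric space, and it is invariant under the mapping class group.

\begin{proposition}\label{ue}
For every $\epsilon>0$, the set
\[V_\epsilon=\{(F,[\mu])\in\sY;\ \diam N(\mu)<\epsilon\}\]
is open and dense in $\sY$.
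\end{proposition}

\begin{proof}
It is open by the upper semicontinuity of $\diam N(\mu)$. To prove density, we approximate a given pair $(F_\Psi,[\gamma])$.

The twist $T_\gamma$ fixes $\overline{\sT}_\gamma$ pointwise. Hence $T_\gamma\circ F_\Psi=F_\Psi$, and the distances $\dwp(X,T_\gamma^MX)$ are bounded. By \eqref{equi}, all the powers $T_\gamma^M$ are $L$-Lipschitz on $\bd$ for a single constant $L$.

Let $\epsilon'>0$. By Proposition \ref{filling}, there is a point $(F,[\mu_1],\dots,[\mu_p])\in\sX$ such that $\mu_1$ is arational and $F$ is within $\epsilon'/L$ of $F_\Psi$. Write this point as the limit of $x(\Psi_k)$ for complete systems $\Psi_k$, and choose a curve $\gamma_k$ in the multicurve of $\Psi_k$. Along a subsequence, $[\gamma_k]\to[\mu]$. Then $(F,[\mu])\in\sY$ and $i(\mu,\mu_1)=0$. So $\mu$ is arational.

The points $(T_\gamma^M\circ F,\,T_\gamma^M[\mu])$ belong to $\sY$, and their first coordinates are within $\epsilon'$ of $F_\Psi$. Every element of the compact set $N(\mu)$ is arational, and so meets $\gamma$. By (L1), the sets
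\[N(T_\gamma^M\mu)=T_\gamma^MN(\mu)\]
converge to the point $[\gamma]$. So for large $M$ we obtain a point of $V_\epsilon$ whose two coordinates are within $\epsilon'$ of $F_\Psi$ and $[\gamma]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-simplex}]
For $(F,[\mu])\in\sY$, write $r_u=r_{F(u)}$. We claim that, for all $u,v\in\Delta$ and $t>0$,
\begin{equation}\label{closed}
\ell_\mu(r_u(t))\leq\ell_\mu(X)\qquad\text{and}\qquad\dwp(r_u(t),r_v(t))\leq t|u-v|.
\end{equation}
For the pairs $(F_\Psi,[\gamma])$, this follows from Lemma \ref{bounded} and \eqref{flat}. Both conditions are closed, because rays from $X$ stay in $\Teich(S)$ and length is continuous on $\ML(S)\times\Teich(S)$. This proves \eqref{closed}.

For $\epsilon>0$, let $O_\epsilon\subset\sY$ be the set of points for which there exists $t>0$ with
\[\dwp(r_u(t),r_v(t))>t(|u-v|-\epsilon)\qquad\text{for all }u,v\in\Delta.\]
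This set is open because $\Delta$ is compact. It is dense by \eqref{flat}.

By Proposition \ref{ue} and Baire's theorem, there is a point
\[(F,[\mu])\in\bigcap_{k\geq1}\big(V_{1/k}\cap O_{1/k}\big).\]
The set $N(\mu)$ is a single point, so $\lambda=|\mu|$ is minimal, filling and uniquely ergodic. By \eqref{closed} and \eqref{fiber}, we have $F(\Delta)\subset\partial_\lambda$. The quotient $\dwp(r_u(t),r_v(t))/t$ is nondecreasing in $t$. By \eqref{closed} and the definition of $O_{1/k}$, its limit is $|u-v|$. Neither this limit nor the ending lamination depends on the base point, and the proof is complete.
\end{proof}

\begin{remark}
The laminations with the property in Theorem \ref{mt-simplex} form a set invariant under the mapping class group. Since this group acts minimally on $\PML(S)$, they are dense.
\end{remark}

\section{Proofs of Theorems \ref{mt-dim} and \ref{mt-sys}}\label{last}

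Both proofs use the following consequence of Theorem \ref{mt-tits}(2). If $\partial_\lambda$ has more than one point, then it is path connected for the angle metric. So it contains an arc, and for every $\xi\in\partial_\lambda$ there is $\eta\in\partial_\lambda$ with
\begin{equation}\label{angle}
0<\angle(\xi,\eta)<\pi.
\end{equation}

We quote two results on the asymptotic cones of $\Teich(S)$.
\begin{enumerate}
\item[(A1)] Every compact subset of an asymptotic cone has topological dimension at most $\lceil\zeta(S)/2\rceil$ (Behrstock--Minsky \cite{BeM08}).
\item[(A2)] If $\zeta(S)=3$, then $\Teich(S)$ is strongly hyperbolic relative to the sets $\overline{\sT}_\gamma$, where $\gamma$ runs over the curves which cut $S$ into two parts of complexity one (Brock--Masur \cite{BrM08}).
\end{enumerate}
By \cite{DS05,Sis12}, (A2) means that every asymptotic cone is tree-graded with respect to the ultralimits of these sets. In particular, a connected subset with no cut point lies in one such ultralimit. Also, the ultralimits of two sequences which differ almost everywhere have at most one point in common.

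\begin{proof}[Proof of Theorem \ref{mt-dim}]
The lower bound for $D(S)$ is Theorem \ref{mt-simplex} if $\zeta(S)\geq4$, and is Theorem \ref{mt-tits}(1) otherwise.

Consider an asymptotic cone based at $X$, with scales $t_k\to\infty$. By \eqref{cone}, the map $(a,\xi)\mapsto(r_\xi(at_k))_k$ embeds the Euclidean cone over $(\bd,\angle)$ isometrically into it. So a $d$-ball in $(\partial_\lambda,\angle)$ gives a $(d+1)$-ball in the asymptotic cone. The upper bound follows from (A1). For $\zeta(S)=2$ it shows that $\partial_\lambda$ contains no arc, and so is a single point.

Now let $\zeta(S)=3$, and suppose that $\xi,\eta\in\partial_\lambda$ satisfy \eqref{angle}. For each $t$, choose a curve $\gamma(t)$ as in (A2) for which
\[f(t)=\dwp\big(X,\overline{\sT}_{\gamma(t)}\big)+\dwp\big(r_\xi(t),\overline{\sT}_{\gamma(t)}\big)\]
is within $1$ of its smallest possible value.

The points $\xi$ and $\eta$ may be chosen on an arc of $(\partial_\lambda,\angle)$. In every asymptotic cone based at $X$, the cone over this arc is connected, has no cut point, and contains the limit of $r_\xi$. By (A2), it follows that $f(t)=o(t)$. By convexity, the whole segment $r_\xi([0,t])$ lies within $f(t)$ of $\overline{\sT}_{\gamma(t)}$.

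If $\gamma(t)\neq\gamma(t')$ for arbitrarily large $t\leq t'\leq2t$, then two ultralimits as in (A2) would share a segment. So $\gamma(t)$ equals a fixed curve $\gamma$ for all large $t$. The function $\dwp(r_\xi(t),\overline{\sT}_\gamma)$ is convex and $o(t)$, so it is bounded. Hence $\xi$ is the class of a ray in $\overline{\sT}_\gamma$, and $\gamma$ is bounded along $\xi$. This contradicts Lemma \ref{ending}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-sys}]
Take $X=r(0)$, so that $r=r_\xi$ for some $\xi\in\partial_\lambda$. Suppose that $\partial_\lambda$ is not a single point, and choose $\eta$ as in \eqref{angle}. Put $\theta(t)=\angle_{r(t)}(\xi,\eta)$. Distinct geodesics from $X$ have distinct tangent vectors, so
\begin{equation}\label{theta}
0<\theta(0)\leq\theta(t)\leq\angle(\xi,\eta)<\pi.
\end{equation}

Let $a(t)=\sqrt{s(t)}/(2K)$ and $k(t)=\kappa(s(t)/4)$. By Theorem \ref{lip}, the systole is at least $s(t)/4$ on the ball of radius $a(t)$ about $r(t)$. So all sectional curvatures on this ball are at most $-k(t)$.

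Fix $t_0>0$. For large $T$, put $f(t)=\dwp(r_\eta(T),r(t))$ on $[0,t_0]$. The geodesic from $r_\eta(T)$ to $r(t)$ lies in negative curvature, and its final portion of length $a(t)$ lies in curvature at most $-k(t)$. The Hessian comparison theorem gives
\[f''(t)\geq\sqrt{k(t)}\,\tanh\!\big(a(t)\sqrt{k(t)}\big)\,\big(1-f'(t)^2\big)\geq c\,a(t)k(t)\,\big(1-f'(t)^2\big).\]
Here $c>0$ depends only on $S$, because $k(t)\leq1$ and $s(t)\leq B$.

As $T\to\infty$, we have $f'(0)\to-\cos\theta(0)$ and $f'(t_0)\to-\cos\theta(t_0)$. Since $f'$ is nondecreasing, \eqref{theta} shows that $|f'|<1$ on $[0,t_0]$ for large $T$. Divide by $1-(f')^2$, integrate, and let $T\to\infty$. This gives
\[c\int_0^{t_0}a(t)k(t)\,dt\leq\artanh(\cos\theta(0))-\artanh(\cos\theta(t_0)).\]
By \eqref{theta}, the right side is bounded independently of $t_0$. This contradicts the hypothesis.
\end{proof}

\begin{remark}
If $s(t)$ does not tend to $0$, then by Theorem \ref{lip} it is bounded below by a positive constant on a set of infinite measure, and the integral in Theorem \ref{mt-sys} diverges. It would be interesting to find the exact rate of decay of the systole at which uniqueness begins to fail.
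\end{remark}

\begin{thebibliography}{BLMR19}

\bibitem[Bal95]{Bal95} W. Ballmann, \emph{Lectures on spaces of nonpositive curvature}, DMV Seminar 25, Birkh\"auser, 1995.

\bibitem[Beh06]{Beh06} J. Behrstock, \emph{Asymptotic geometry of the mapping class group and Teichm\"uller space}, Geom. Topol. 10 (2006).

\bibitem[BeM08]{BeM08} J. Behrstock and Y. Minsky, \emph{Dimension and rank for mapping class groups}, Ann. of Math. 167 (2008).

\bibitem[BH99]{BH99} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[Bro03]{Bro03} J. Brock, \emph{The Weil-Petersson metric and volumes of 3-dimensional hyperbolic convex cores}, J. Amer. Math. Soc. 16 (2003).

\bibitem[BCM12]{BCM12} J. Brock, R. Canary and Y. Minsky, \emph{The classification of Kleinian surface groups, II: The ending lamination conjecture}, Ann. of Math. 176 (2012).

\bibitem[BLMR19]{BLMR19} J. Brock, C. Leininger, B. Modami and K. Rafi, \emph{Limit sets of Weil-Petersson geodesics}, Int. Math. Res. Not. (2019).

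\bibitem[BrM08]{BrM08} J. Brock and H. Masur, \emph{Coarse and synthetic Weil-Petersson geometry: quasi-flats, geodesics and relative hyperbolicity}, Geom. Topol. 12 (2008).

\bibitem[BMM10]{BMM10} J. Brock, H. Masur and Y. Minsky, \emph{Asymptotics of Weil-Petersson geodesics I: ending laminations, recurrence, and flows}, Geom. Funct. Anal. 19 (2010).

\bibitem[BMM11]{BMM11} J. Brock, H. Masur and Y. Minsky, \emph{Asymptotics of Weil-Petersson geodesics II: bounded geometry and unbounded entropy}, Geom. Funct. Anal. 21 (2011).

\bibitem[BMo15]{BMo15} J. Brock and B. Modami, \emph{Recurrent Weil-Petersson geodesic rays with non-uniquely ergodic ending laminations}, Geom. Topol. 19 (2015).

\bibitem[CP12]{CP12} W. Cavendish and H. Parlier, \emph{Growth of the Weil-Petersson diameter of moduli space}, Duke Math. J. 161 (2012).

\bibitem[CK00]{CK00} C. Croke and B. Kleiner, \emph{Spaces with nonpositive curvature and their ideal boundaries}, Topology 39 (2000).

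\bibitem[DW03]{DW03} G. Daskalopoulos and R. Wentworth, \emph{Classification of Weil-Petersson isometries}, Amer. J. Math. 125 (2003).

\bibitem[DS05]{DS05} C. Dru\c{t}u and M. Sapir, \emph{Tree-graded spaces and asymptotic cones of groups}, Topology 44 (2005).

\bibitem[FLM18]{FLM18} T. Fern\'os, J. L\'ecureux and F. Math\'eus, \emph{Random walks and boundaries of CAT(0) cubical complexes}, Comment. Math. Helv. 93 (2018).

\bibitem[Gab09]{Gab09} D. Gabai, \emph{Almost filling laminations and the connectivity of ending lamination space}, Geom. Topol. 13 (2009).

\bibitem[GM91]{GM91} F. Gardiner and H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).

\bibitem[HM79]{HM79} J. Hubbard and H. Masur, \emph{Quadratic differentials and foliations}, Acta Math. 142 (1979).

\bibitem[Iva92]{Iva92} N. Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

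\bibitem[Kla99]{Kla99} E. Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, preprint (1999); Groups Geom. Dyn. 16 (2022).

\bibitem[LLR18]{LLR18} C. Leininger, A. Lenzhen and K. Rafi, \emph{Limit sets of Teichm\"uller geodesics with minimal non-uniquely ergodic vertical foliation}, J. Reine Angew. Math. 737 (2018).

\bibitem[Mas76]{Mas76} H. Masur, \emph{Extension of the Weil-Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. 43 (1976).

\bibitem[MM99]{MM99} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. 138 (1999).

\bibitem[MM00]{MM00} H. Masur and Y. Minsky, \emph{Geometry of the complex of curves II: Hierarchical structure}, Geom. Funct. Anal. 10 (2000).

\bibitem[Min10]{Min10} Y. Minsky, \emph{The classification of Kleinian surface groups, I: Models and bounds}, Ann. of Math. 171 (2010).

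\bibitem[MiM21]{MiM21} Y. Minsky and B. Modami, \emph{Bottlenecks for Weil-Petersson geodesics}, Adv. Math. 381 (2021).

\bibitem[Mod15]{Mod15} B. Modami, \emph{Prescribing the behavior of Weil-Petersson geodesics in the moduli space of Riemann surfaces}, J. Topol. Anal. 7 (2015).

\bibitem[Mod16]{Mod16} B. Modami, \emph{Asymptotics of a class of Weil-Petersson geodesics and divergence of Weil-Petersson geodesics}, Algebr. Geom. Topol. 16 (2016).

\bibitem[Mor16]{Mor16} M. Moran, \emph{Metrics on visual boundaries of CAT(0) spaces}, Geom. Dedicata 183 (2016).

\bibitem[Sis12]{Sis12} A. Sisto, \emph{On metric relative hyperbolicity}, arXiv:1210.8081.

\bibitem[Tro86]{Tro86} A. Tromba, \emph{On a natural algebraic affine connection on the space of almost complex structures and the curvature of Teichm\"uller space with respect to its Weil-Petersson metric}, Manuscripta Math. 56 (1986).

\bibitem[Wolf12]{Wolf12} M. Wolf, \emph{The Weil-Petersson Hessian of length on Teichm\"uller space}, J. Differential Geom. 91 (2012).

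\bibitem[Wol86]{Wol86} S. Wolpert, \emph{Chern forms and the Riemann tensor for the moduli space of curves}, Invent. Math. 85 (1986).

\bibitem[Wol87]{Wol87} S. Wolpert, \emph{Geodesic length functions and the Nielsen problem}, J. Differential Geom. 25 (1987).

\bibitem[Wol03]{Wol03} S. Wolpert, \emph{Geometry of the Weil-Petersson completion of Teichm\"uller space}, Surveys in Differential Geometry VIII, Int. Press, 2003.

\bibitem[Wol06]{Wol06} S. Wolpert, \emph{Weil-Petersson perspectives}, in: Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. 74, Amer. Math. Soc., 2006.

\bibitem[Wol08]{Wol08} S. Wolpert, \emph{Behavior of geodesic-length functions on Teichm\"uller space}, J. Differential Geom. 79 (2008).

\bibitem[Wu19]{Wu19} Y. Wu, \emph{Growth of the Weil-Petersson inradius of moduli space}, Ann. Inst. Fourier 69 (2019).

\bibitem[Wu26]{Wu26} Y. Wu, \emph{The Weil-Petersson diameter of moduli space for large genus}, arXiv:2610.19707.

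\bibitem[Yam04]{Yam04} S. Yamada, \emph{On the geometry of Weil-Petersson completion of Teichm\"uller spaces}, Math. Res. Lett. 11 (2004).

\end{thebibliography}

\end{document}
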